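\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\rd}{\mathbb{R}^3}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
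\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[Sharp rate for the Kac particle system]{Sharp and uniform in time rate of convergence of the Kac particle system for hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Kac's particle system for the spatially homogeneous Boltzmann equation with non-cutoff hard potentials or hard spheres. If the initial law has a moment of some order $q>4$, the expected squared Wasserstein distance between the empirical measure and the solution is $O(N^{-1/2})$, uniformly in time. The exponent $1/2$ cannot be improved, and the estimate fails for $q<4$. For $2<q\le4$ we obtain the optimal exponent up to an arbitrarily small loss. The proof uses a maximum principle for the Laplacian of the test functions in place of a coupling.
\end{abstract}

\maketitle

\section{Introduction and main results}

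\subsection{The Boltzmann equation}
The velocity distribution $f_t$ of a spatially homogeneous dilute gas in $\rd$ evolves according to
\begin{equation}\label{be}
\partial_tf_t(v)=\int_{\rd}dv_*\int_{\Sp}d\sigma\,B(|v-v_*|,\theta)\big[f_t(v')f_t(v'_*)-f_t(v)f_t(v_*)\big].
\end{equation}
Here $\theta$ is the angle between $\sigma$ and $v-v_*$, and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
General background can be found in Villani \cite{Vrev}.

\subsection{Assumptions}
Throughout, $B(|v-v_*|,\theta)\sin\theta=(2\pi)^{-1}|v-v_*|^\gamma\beta(\theta)$, where $\beta$ is measurable and, as symmetry allows, vanishes for $\theta>\pi/2$. We assume that for some $0<c_0\le c_1$ one of the following holds on $(0,\pi/2]$:
\begin{align}
&\gamma\in(0,1),\quad \nu\in(0,1),\quad c_0\theta^{-1-\nu}\le\beta(\theta)\le c_1\theta^{-1-\nu};\tag{HP}\label{HP}\\
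&\gamma\in(0,1],\quad c_0\sin\theta\le\beta(\theta)\le c_1.\tag{HS}\label{HS}
\end{align}
Condition \eqref{HP} covers all repulsive forces $1/r^s$ with $s>5$. Condition \eqref{HS} covers hard spheres ($\gamma=1$, $\beta=\sin\theta$), as well as the kernel with $\gamma=1$ and constant $\beta$ which bears that name in \cite{LXZ}. In both cases we can fix
\begin{equation}\label{alpha}
\alpha\in(1-\gamma,1)\quad\text{such that}\quad\int_0^{\pi/2}\theta^\alpha\beta(\theta)d\theta<\infty .
\end{equation}

\subsection{Some notations}
We write $\la v=(1+|v|^2)^{1/2}$, $\BB_R=\{|v|\le R\}$ and $\la{h,\phi}=\int\phi\,dh$. For a probability measure $f$ on $\rd$, let
\[
m_k(f)=\int\la v^kf(dv),\qquad \Pi f=\int(v,|v|^2)f(dv)\in\mathbb R^4,
\]
and let $\cP_k$ be the set of those $f$ with $m_k(f)<\infty$. The quadratic Wasserstein distance is denoted by $\cW_2$. For $p\in(2,3)$ and a signed measure $h$ with a finite moment of order $p$, set
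\[
\|h\|_{-2,p}=\sup\big\{\la{h,\phi}:\ \phi\in C(\rd),\ |\phi|\le\la v^p,\ |\Delta\phi|\le\la v^{p-2}\big\},
\]
the Laplacian being understood in the sense of distributions. This norm controls $\cW_2^2$, see Lemma \ref{w2}.

\subsection{Weak solutions}
Let $\oint$ denote the average over the vectors $\sigma$ making a given angle $\theta$ with $v-v_*$. Define
\begin{align*}
A_\theta\phi(v,v_*)&=\oint\big[\phi(v')+\phi(v'_*)-\phi(v)-\phi(v_*)\big],\\
\cA\phi(v,v_*)&=|v-v_*|^\gamma\int_0^{\pi/2}A_\theta\phi(v,v_*)\beta(\theta)d\theta .
\end{align*}
The function $\cA\phi$ is symmetric and vanishes on the diagonal.

\begin{defin}\label{dfsol}
Let $p\in(2,3)$ and $f_0\in\cP_p$. A weakly continuous family $(f_t)_{t\ge0}$ of probability measures is a weak solution of \eqref{be} if $\int_0^Tm_{p+\gamma}(f_t)dt<\infty$ for all $T$, and if for every bounded Lipschitz function $\phi$,
\begin{equation}\label{wbe}
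\la{f_t,\phi}=\la{f_0,\phi}+\frac12\int_0^t\la{f_\tau\otimes f_\tau,\cA\phi}\,d\tau .
\end{equation}
\end{defin}

By truncation, \eqref{wbe} extends to functions with $|\nabla\phi|\le C\la v^{p-1}$. In particular $\Pi f_t$ is constant. The following statement is proved in Section \ref{dualsec}.

\begin{theo}\label{wp}
Assume \eqref{HP} or \eqref{HS} and let $p\in(2,3)$. Each $f_0\in\cP_p$ is the initial value of a unique weak solution $f_t=S_tf_0$. For all $k>2$ and $t>0$,
\begin{equation}\label{mom}
m_k(f_t)\le\max\{m_k(f_0),C_km_2(f_0)^{k/2}\},\quad m_k(f_t)\le C_k\big(m_2(f_0)^{k/2}+t^{-k/\gamma}\big).
\end{equation}
Moreover, if $m_p(f_0),m_p(\tilde f_0)\le K$ and $t\le T$, then
\begin{equation}\label{stab}
\|S_tf_0-S_t\tilde f_0\|_{-2,p}\le C_{K,T}\|f_0-\tilde f_0\|_{-2,p}.
\end{equation}
\end{theo}

By uniqueness, $S_tf_0$ does not depend on $p$. When $f_0$ has an exponential moment, it is the solution considered in \cite{LXZ}.

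\subsection{The particle system}
For $N\ge2$, Kac's system \cite{Kac} is the c\`adl\`ag Markov process $(V^1_t,\dots,V^N_t)$ whose generator acts on Lipschitz functions by
\[
\cL_NF(\bv)=\frac1{2(N-1)}\sum_{i\ne j}\int_{\Sp}\big[F(\bv^{ij\sigma})-F(\bv)\big]B(|v_i-v_j|,\theta)d\sigma ,
\]
where $\bv^{ij\sigma}$ is obtained from $\bv$ by letting $v_i$ and $v_j$ collide with parameter $\sigma$. It conserves momentum and energy. For its construction see \cite{H22,LXZ}. We only use the associated martingale problem, which is stable under conditioning at a fixed time, so our results hold for any solution of that problem. We write $\mu^N_t=N^{-1}\sum_i\delta_{V^i_t}$.

\subsection{Main results}

\begin{theo}\label{mr}
Assume \eqref{HP} or \eqref{HS}. Let $f_0\in\cP_q$ with $q>2$, let $f_t=S_tf_0$, and let $V_0^1,\dots,V_0^N$ be independent with law $f_0$.

\emph{(i)} If $q>4$, there is $C$ such that for all $N\ge2$,
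\[
\sup_{t\ge0}\E\big[\cW_2^2(\mu^N_t,f_t)\big]\le C\,N^{-1/2}.
\]

\emph{(ii)} If $2<q\le4$ and $\e>0$, there is $C_\e$ such that for all $N\ge2$,
\[
\sup_{t\ge0}\E\big[\cW_2^2(\mu^N_t,f_t)\big]\le C_\e\,N^{-(1-2/q)+\e}.
\]
The same bounds hold for $\sup_{t\ge0}\E\|\mu^N_t-f_t\|_{-2,p}$ if $p>2$ is close enough to $2$.
\end{theo}

We deduce this from an estimate which requires no independence.

\begin{theo}\label{gen}
Assume \eqref{HP} or \eqref{HS}. Let $2<p<r\le3$, let $f_0\in\cP_p$ not be a Dirac mass, and let $f_t=S_tf_0$. There is $C=C(B,p,r,f_0)$ such that for all $N\ge2$ and every law of the initial configuration,
\[
\sup_{t\ge0}\E\|\mu_t^N-f_t\|_{-2,p}\le C\,\E\bigg[\|\mu_0^N-f_0\|_{-2,p}+\Big(\frac{m_{2r}(\mu_0^N)}N\Big)^{1/2}\bigg].
\]
\end{theo}

\begin{rem}[Optimality]
(a) Let $f_0$ give mass $1/2$ to each of two balls $O,O'$ at distance $1$; it may be smooth. Then $\E\cW_2^2(\mu^N_0,f_0)\ge\E|\mu_0^N(O)-1/2|\ge cN^{-1/2}$. Thus (i) is sharp.

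(b) Let $q'>q$ and $f_0(|v|>x)=x^{-q'}$ for $x\ge1$. With probability at least $1/4$, all initial speeds are at most $L=N^{1/q'}$. In that case $\cW_2^2(\mu_0^N,f_0)\ge\int(|v|-L)_+^2f_0(dv)=cN^{-(1-2/q')}$. Thus (i) fails for $q<4$, and the exponent $1-2/q$ in (ii) cannot be raised.

(c) For the norm $\|\cdot\|_{-2,p}$, the rate $N^{-1/2}$ is sharp at every time and for every $f_0$ which is not a Dirac mass. Indeed, this norm controls the error on the momentum, which is conserved.
\end{rem}

\subsection{Known results, approaches and comments}
Propagation of chaos was formulated by Kac \cite{Kac} and proved for hard spheres by Sznitman \cite{Sz}. Mischler and Mouhot \cite{MM} obtained rates which are uniform in time, for Maxwell molecules and hard spheres. For Maxwell molecules, Cortez and Fontbona \cite{CF} reached $N^{-1/3+\e}$ for $\E\cW_2^2$. For hard spheres and a weighted distance of $\cW_1$ type, Norris \cite{No} proved the rate $N^{-1/3}$, in probability and on bounded time intervals, when the initial data have more than $8$ moments. Heydecker \cite{H19} then obtained $N^{-1/3+\e}$ uniformly in time, with sufficiently many moments and a H\"older dependence on the initial error.

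For non-cutoff hard potentials, Heydecker \cite{H22} proved well-posedness and a logarithmic rate on bounded intervals, assuming a large number of moments. The work closest to ours is that of Liu, Xu and Zhang \cite{LXZ}. They prove $\sup_{[0,T]}\E\cW_2^2\le C_{\e,T}N^{-1/3+\e}$ when $\int e^{|v|^{p_0}}f_0(dv)<\infty$ for some $p_0>\gamma$. They also assume a convexity condition on $\beta$ and, for hard spheres, that $f_0$ has a density. An almost optimal rate was known for the simpler Nanbu system on bounded intervals, by Fournier and Mischler \cite{FM16}. Moderately soft potentials have been treated recently in \cite{FM26,LXZ26}.

Theorem \ref{mr}-(i) improves the exponent of \cite{LXZ} to $1/2$, holds on the whole half-line, and needs none of these additional assumptions. Both the rate and the moment condition are those of Fournier and Guillin \cite{FG} for an i.i.d.\ sample. Theorem \ref{wp} lowers the moment assumption of \cite{H22} to any order larger than $2$, within the class of Definition \ref{dfsol}.

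Our approach starts from the fact that $\cW_2^2$ is bounded by a dual norm of order two. This is Rio's inequality \cite{Rio} in dimension one, and its sharp form in any dimension is due to Bo\l botowski and Bouchitt\'e \cite{BB}. Since $2>3/2$, an empirical measure in $\rd$ fluctuates at the scale $N^{-1/2}$ in such a norm. We propagate this norm by means of the linear dual equation used by Norris \cite{No}. The main point is that the Laplacian of the test function evolves, up to lower order terms, under a Markov generator. This yields a maximum principle without any cutoff. The fluctuations are then handled by applying It\^o's formula to a smoothed version of the norm. For large times, we show that the Boltzmann flow is a strict contraction, up to conserved quantities.

Several other ideas are borrowed. The commutation \eqref{comm} is a form of Bobylev's identity \cite{Bo}, and \eqref{canc} is the cancellation lemma of \cite{ADVW}. Povzner's damping was used to absorb the growth of a weighted distance by Heydecker \cite{H22}, and by Fournier and Heydecker \cite{FH} for the Landau equation. Deducing uniform estimates from the stability of the limit equation is the strategy of \cite{MM,H19}. In Section \ref{large} we use elementary versions of the compactness of the gain term (Lions \cite{Li}) and of the regularity of the iterated gain term (Abrahamsson \cite{Ab}, Lu and Mouhot \cite{LM}). We also add a constant to a Lyapunov weight, as in the proof of Harris' theorem in \cite{HM}.

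Some questions remain. We do not treat $\nu\ge1$, we do not remove the $\e$ in (ii), and our constants are not explicit. We do not claim that $N^{-1/2}$ is optimal for $\cW_2^2$ at a fixed positive time, and our bounds do not imply the $\cW_1$ rates of \cite{No,H19}.

\subsection{Plan of the paper}
Section \ref{prel} introduces the norm we work with and contains the main computation. Section \ref{bounded} compares the particle system with the Boltzmann flow on bounded time intervals. Section \ref{large} compares two Boltzmann flows for large times and concludes. Constants $C$ may depend on $B,p,r,\alpha$, but never on $N$.

\section{Preliminaries}\label{prel}

From now on $2<p<r\le3$ are fixed and $w(v)=\la v^{p-2}$. Let $Y$ be the space of Borel functions with $\|\zeta\|_Y=\sup|\zeta|/w<\infty$.

\subsection{An equivalent norm}
For a parameter $\Lambda\ge100$, to be fixed in Lemma \ref{core}, set
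\[
D=-\Delta+V,\qquad V(v)=\Lambda\la v^{-2}.
\]
Let $G(v,x)\ge0$ be the increasing limit of the Dirichlet Green functions of $D$ on large balls, and let $\cG\zeta(v)=\int G(v,x)\zeta(x)dx$. For $2\le k\le5$ we have $D\la v^k\ge\frac\Lambda2\la v^{k-2}$, so the maximum principle gives
\begin{equation}\label{barrier}
\cG\la\cdot^{k-2}\le2\Lambda^{-1}\la\cdot^k .
\end{equation}
If $\zeta=O(\la v^2)$, then $\cG\zeta$ is the only continuous solution of $D\phi=\zeta$ which is $O(\la v^4)$; uniqueness follows by comparison with small multiples of $\la v^5$. Write $[\cdot]_{\alpha',O}$ for the H\"older seminorm on $O$, and define
\begin{align*}
\cN_{k,\alpha'}(\phi)&=\sup_{R\ge1}R^{-k}\Big(\Lambda\sup_{\BB_R}|\phi|+\Lambda^{\frac12}R\sup_{\BB_R}|\nabla\phi|+\Lambda^{\frac{1-\alpha'}2}R^{1+\alpha'}[\nabla\phi]_{\alpha',\BB_R}\Big),\\
\|U\|_{(k)}^2&=\int_{\rd}U(x)^2\la x^{2k-1}dx .
\end{align*}

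\begin{lem}\label{ell}
\emph{(i)} If $k\in[2,3]$, $\alpha'\in(0,1)$ and $|\zeta|\le\la v^{k-2}$, then $\cN_{k,\alpha'}(\cG\zeta)$ is bounded by a constant depending only on $\alpha'$, and not on $\Lambda$.

\emph{(ii)} If $k\in[2,4]$, then $\|G(v,\cdot)\|_{(k)}\le C_\Lambda\la v^k$ and
\[
\|G(v,\cdot)-G(\tilde v,\cdot)\|^2_{(k)}\le C_\Lambda|v-\tilde v|(\la v+\la{\tilde v})^{2k-1}.
\]
\end{lem}

\begin{proof}
(i) Let $\phi=\cG\zeta$. By \eqref{barrier}, $|\phi|\le C\Lambda^{-1}R^k$ and $|\Delta\phi|\le CR^{k-2}$ on $\BB_{2R}$. Set $\ell=R\Lambda^{-1/2}$. On any ball $O$ of radius $\ell$ centred in $\BB_R$, the interior estimate for the Poisson equation gives
\[
\ell\sup_O|\nabla\phi|+\ell^{1+\alpha'}[\nabla\phi]_{\alpha',O}\le C\sup_{\BB_{2R}}\big(|\phi|+\ell^2|\Delta\phi|\big)\le C\Lambda^{-1}R^k .
\]
For two points at distance more than $\ell$, the H\"older quotient is bounded by $2\ell^{-\alpha'}\sup_{\BB_R}|\nabla\phi|$. This proves (i).

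(ii) Let $\zeta$ be bounded and compactly supported, with $\int\zeta^2\la x^{1-2k}dx\le1$. The weight $\varrho=\la x^{-2k-1}$ satisfies $\Delta\varrho\le V\varrho$. Hence the solution of the Dirichlet problem $D\phi=\zeta$ on a ball satisfies
\[
\int\varrho\,\phi\,\zeta=\int\varrho|\nabla\phi|^2+\int\big(V\varrho-\tfrac12\Delta\varrho\big)\phi^2\ge\frac\Lambda2\int\phi^2\la x^{-2k-3}.
\]
By Cauchy--Schwarz, $\int\phi^2\la x^{-2k-3}\le C$, and this passes to $\phi=\cG\zeta$. The equation then gives $\int(\Delta\phi)^2\la x^{1-2k}\le C_\Lambda$. Therefore, for $R\ge1$, the function $R^{-k}\phi(R\,\cdot)$ and its Laplacian are bounded in $L^2(\BB_2)$. So this function is bounded in $H^2(\BB_1)\subset C^{1/2}(\BB_1)$. Scaling back and taking the supremum over $\zeta$ gives (ii).
\end{proof}

We write $\cN=\cN_{p,\alpha}$ and fix $C_0$, independent of $\Lambda$, such that $\cN(\cG\zeta)\le C_0\|\zeta\|_Y$. For a signed measure $h$ with a moment of order $p$, let $\cG h=\int G(v,\cdot)h(dv)$ and
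\[
\|h\|=\sup_{|\zeta|\le w}\la{h,\cG\zeta}=\int|\cG h|\,w .
\]
By \eqref{barrier} and the identity $\phi=\cG D\phi$, this norm is equivalent to $\|\cdot\|_{-2,p}$. For $\mu,f\in\cP_p$ we have
\begin{equation}\label{easy}
\|\mu-f\|\le m_p(\mu)+m_p(f),\qquad|m_p(\mu)-m_p(f)|+|\Pi\mu-\Pi f|\le C\|\mu-f\| .
\end{equation}

The next lemma is a variant of the inequality of \cite{BB} which does not require equal barycentres.

\begin{lem}\label{w2}
For $\mu,f\in\cP_p$ we have $\cW_2^2(\mu,f)\le Cm_2(f)\|\mu-f\|_{-2,p}$.
\end{lem}

\begin{proof}
An optimal plan $\pi$ is concentrated on the subdifferential of a proper lower semicontinuous convex function $\psi$, see \cite[Chapter 2]{Vot}. The Moreau envelope $\Psi(z)=\min_x\{\psi(x)+\frac12|z-x|^2\}$ satisfies $0\le\nabla^2\Psi\le I$, and $\nabla\Psi(x+y)=y$ when $y\in\partial\psi(x)$. Let $\phi(z)=\frac12|z|^2-\frac12\Psi(2z)$. Then $\nabla\phi$ is $1$-Lipschitz, and $\nabla\phi(\frac{x+y}2)=\frac{x-y}2$ for $\pi$-almost every $(x,y)$. Expanding at the midpoint, we find
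\[
\phi(x)-\phi(y)\ge\tfrac14|x-y|^2,\qquad|\nabla\phi(0)|\le|x|+|y| .
\]
Integrating against $\pi$, we get
\[
\cW_2^2(\mu,f)\le4\la{\mu-f,\phi-\phi(0)}\le C(m_1(\mu)+m_1(f))\|\mu-f\|_{-2,p}.
\]
Since $m_2(\mu)\le m_2(f)+6\|\mu-f\|_{-2,p}$, the result follows if $\|\mu-f\|_{-2,p}\le1$. Otherwise use $\cW_2^2(\mu,f)\le2m_2(\mu)+2m_2(f)$.
\end{proof}

\subsection{The main computation}
We use the abbreviations
\[
z=v-v_*,\qquad c=\cos(\theta/2),\qquad s=\sin(\theta/2),\qquad R=\la v+\la{v_*}.
\]
Then $|v'-v_*|=c|z|$, $|v'-v|=|v'_*-v_*|=s|z|$ and $\la{v'},\la{v'_*}\le R$. Hence, if $k\ge1$ and $|\nabla\phi|\le\la\cdot^{k-1}$,
\begin{equation}\label{lip}
|\phi(v')+\phi(v'_*)-\phi(v)-\phi(v_*)|\le\theta R^k .
\end{equation}
Since $|\la y-|y-v_*||\le\la{v_*}$ for every $y$, we also have
\begin{equation}\label{geo}
|\la{v'}-c\la v|\le2\la{v_*},\qquad|\la{v'_*}-s\la v|\le2\la{v_*}.
\end{equation}
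For $\e\le1/10$, let $\Omega_\e=\{(v,v_*):\la{v_*}\le\e\la v\}$. On $\Omega_\e$, the numbers $|z|$, $\la{v'}$ and $R$ lie in $[\frac12\la v,2\la v]$. Outside $\Omega_\e$, $R\le C_\e\la{v_*}$. We shall use that
\begin{equation}\label{small}
\int_0^{\pi/2}\min(\theta,\e)\beta(\theta)d\theta\to0\quad\text{as }\e\to0 .
\end{equation}

For $n\ge2$, let $\beta_n=\beta\ind_{\{\theta\ge1/n\}}$ and let $\cA_n$ be the corresponding operator. For $g\in\cP_{p+\gamma}$, write $m(g)=m_{p+\gamma}(g)$ and
\begin{align*}
L_g\phi(v)&=\int\cA\phi(v,v_*)g(dv_*),\qquad L^n_g\phi(v)=\int\cA_n\phi(v,v_*)g(dv_*),\\
J\zeta(v)&=\iint|z|^\gamma\oint\big[c^2\zeta(v')+s^2\zeta(v'_*)\big]\beta_n(\theta)d\theta\,g(dv_*),\qquad\kappa=J1 .
\end{align*}
The operator $J$ is positive and depends on $(n,g)$. Note that $\kappa\le C_n(\la v^\gamma+m(g))$. By the symmetry of $\cA\phi$,
\begin{equation}\label{bil}
\tfrac12\la{\mu\otimes\mu-f\otimes f,\cA\phi}=\la{\mu-f,L_g\phi}\quad\text{with }g=\tfrac12(\mu+f).
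\end{equation}

\begin{lem}\label{core}
One can fix $\Lambda\ge100$ and $a,b>0$ so that, for all $n\ge2$, $g\in\cP_{p+\gamma}$ and $\zeta\in Y$, the function $\phi=\cG\zeta$ satisfies
\[
D(L^n_g\phi)=J\zeta-\kappa\zeta+\cR\phi,
\]
where $\cR$ is linear and
\begin{align}
Jw&\le\kappa w-3a\la v^\gamma w+\tfrac b2m(g),\label{lyap}\\
|\cR\phi|&\le\frac{\cN(\phi)}{3C_0}\Big(a\la v^\gamma w+\tfrac b2m(g)\Big).\label{rem}
\end{align}
In particular, the operator $\cT=J+\cR\cG$ satisfies
\begin{equation}\label{T}
|\cT\zeta|\le\big(\kappa-2a\la v^\gamma+b\,m(g)\big)w\,\|\zeta\|_Y .
\end{equation}
\end{lem}

\begin{proof}
\step1 Let $\Sigma_\vartheta F(z)$ be the average of $F$ over the circle of vectors which have length $|z|$ and make the angle $\vartheta$ with $z$. By the Funk--Hecke formula, $\Sigma_\vartheta$ multiplies spherical harmonics of degree $l$ by the Legendre polynomial $P_l(\cos\vartheta)$. So it preserves integrals over centred spheres and is a contraction on $L^2$ of centred balls. It commutes with $\Delta$ on polynomials, hence on $H^2_{loc}$.

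Fix $\theta$ and $v_*$. With $F=\phi(v_*+\cdot)$, we have $\oint\phi(v')=\Sigma_{\theta/2}F(cz)$ and $\oint\phi(v'_*)=\Sigma_{(\pi-\theta)/2}F(sz)$. Consequently,
\begin{equation}\label{comm}
\Delta_vA_\theta\phi=\oint\big[c^2\Delta\phi(v')+s^2\Delta\phi(v'_*)\big]-\Delta\phi(v).
\end{equation}
Collisions commute with dilations about $v_*$. Thus $z\cdot\nabla_vA_\theta\phi=A_\theta\chi$, where $\chi(y)=(y-v_*)\cdot\nabla\phi(y)$. Since $\Delta|z|^\gamma=\gamma(\gamma+1)|z|^{\gamma-2}$, Leibniz' rule gives, in the sense of distributions,
\[
D_v\big(|z|^\gamma A_\theta\phi\big)=|z|^\gamma\Big(\oint\big[c^2\zeta(v')+s^2\zeta(v'_*)\big]-\zeta(v)\Big)+E_1+|z|^\gamma E_2,
\]
where
\begin{align*}
E_1&=-\gamma|z|^{\gamma-2}A_\theta\psi,\qquad\psi=2\chi+(\gamma+1)\phi,\\
E_2&=V(v)\oint\Big[\big(\la{v'}^2-c^2\la v^2\big)\frac{\phi(v')}{\la{v'}^2}+\big(\la{v'_*}^2-s^2\la v^2\big)\frac{\phi(v'_*)}{\la{v'_*}^2}-\phi(v_*)\Big].
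\end{align*}
We put $E_1=0$ at $z=0$, and define $\cR\phi=\iint(E_1+|z|^\gamma E_2)\beta_n(\theta)d\theta\,g(dv_*)$.

\step2 We prove \eqref{lyap}. Let $X=c^2w(v')+s^2w(v'_*)-w(v)$. On $\Omega_\e$, both $X$ and $(c^p+s^p-1)w(v)$ are $O(\theta w(v))$. By \eqref{geo} and the inequality $|x^{p-2}-y^{p-2}|\le|x-y|^{p-2}$, their difference is also $O(\e^{p-2}w(v))$. Set
\[
12a=\int_{\pi/4}^{\pi/2}(1-c^p-s^p)\beta(\theta)d\theta>0 .
\]
By \eqref{small}, for $\e$ small enough, $|z|^\gamma\int\oint X\beta_nd\theta\le-3a\la v^\gamma w(v)$ on $\Omega_\e$. Outside $\Omega_\e$, we have $|X|\le C\theta R$, so this integral and $\la v^\gamma w(v)$ are both $O(\la{v_*}^{p+\gamma})$. Integrating in $v_*$ gives \eqref{lyap}. Note that $a$ does not depend on $\Lambda$.

\step3 We bound $E_1$. Since $A_\theta$ kills affine functions, we may subtract from $\phi$ its first order Taylor polynomial at $v_*$. Let $H=[\nabla\phi]_{\alpha,\BB_R}$. The convex set $\BB_R\cap(v_*+\BB_{|z|})$ contains $v,v_*,v',v'_*$. On this set we then have $|\nabla\phi|\le H|z|^\alpha$, and so $[\psi]_\alpha\le CH|z|$. As $\gamma+\alpha>1$,
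\[
|E_1|\le CH\theta^\alpha|z|^{\gamma+\alpha-1}\le C\cN(\phi)\Lambda^{-\frac{1-\alpha}2}\theta^\alpha R^{p-2+\gamma},
\]
with $C$ independent of $\Lambda$. By \eqref{alpha}, we can now fix $\Lambda$ so large that
\[
\int|E_1|\beta\,d\theta\le\frac{\cN(\phi)}{3C_0}\cdot\frac a2\Big(\la v^\gamma w(v)+\la{v_*}^{p+\gamma}\Big).
\]

\step4 We bound $E_2$. Write its last two terms as $\phi(v'_*)-\phi(v_*)-s^2\la v^2\la{v'_*}^{-2}\phi(v'_*)$, and note that $|\la{v'}^2-c^2\la v^2|\le C\theta R^2$. This shows that, everywhere,
\[
|E_2|\le C\cN(\phi)\theta\la v^{-2}R^p .
\]
On $\Omega_\e$, \eqref{geo} also gives $|E_2|\le C\cN(\phi)\e\,w(v)$. By \eqref{small}, a new choice of $\e$ yields
\[
|z|^\gamma\int|E_2|\beta\,d\theta\le\frac{\cN(\phi)}{3C_0}\Big(\frac a2\la v^\gamma w(v)+C\la{v_*}^{p+\gamma}\Big).
\]
This proves \eqref{rem} for $b$ large enough. Finally, \eqref{T} follows from $|J\zeta|\le\|\zeta\|_YJw$, $\cN(\phi)\le C_0\|\zeta\|_Y$ and $w\ge1$.
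\end{proof}

We close the section with the form of Povzner's inequality that we need.

\begin{lem}\label{pov}
For $k>2$ there are $a_k,C_k>0$ such that for all $g\in\cP_{k+\gamma}$,
\[
\tfrac12\la{g\otimes g,\cA\la\cdot^k}\le-a_km_{k+\gamma}(g)+C_km_2(g)^{(k+\gamma)/2}.
\]
The same holds for every $\cA_n$, with the same constants.
\end{lem}

\begin{proof}
By \eqref{lip} and \eqref{geo}, on $\Omega_\e$,
\[
A_\theta\la\cdot^k=(c^k+s^k-1)\la v^k+O(\min(\theta,\e)\la v^k).
\]
For small $\e$, we thus have $\cA\la\cdot^k\le-a'\max(\la v,\la{v_*})^{k+\gamma}$ on $\Omega_\e$, with $a'>0$. By symmetry, this also holds when $(v_*,v)\in\Omega_\e$. In the remaining region $\la v$ and $\la{v_*}$ are comparable. Hence, everywhere,
\[
\cA\la\cdot^k\le-a'\la v^{k+\gamma}+C\la v^{k+\gamma-1}\la{v_*}.
\]
Integrate, then use Young's inequality and $m_1^2\le m_2$.
\end{proof}

\section{The first comparison: bounded time intervals}\label{bounded}

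\subsection{The dual equation}\label{dualsec}
Consider two weak solutions, with difference $h_t$ and half-sum $g_t$. Fix $T>0$ and $n\ge2$. Denote by $\kappa_\tau$ and $\cT_\tau$ the objects associated with $(n,g_{T-\tau})$, and set
\[
y_\tau=\exp\Big(2b\int_0^\tau m(g_{T-\tau'})d\tau'\Big).
\]

\begin{lem}\label{dual}
For $\zeta_0\in Y$, there is a Borel function $\zeta_\tau(v)$ on $[0,T]\times\rd$ such that $\|\zeta_\tau\|_Y\le y_\tau\|\zeta_0\|_Y$ and
\begin{equation}\label{duh}
\zeta_\tau=e^{-\int_0^\tau\kappa}\zeta_0+\int_0^\tau e^{-\int_{\tau'}^\tau\kappa}\,\cT_{\tau'}\zeta_{\tau'}\,d\tau' .
\end{equation}
The function $\phi_\tau=\cG\zeta_\tau$ solves $\partial_\tau\phi_\tau=L^n_{g_{T-\tau}}\phi_\tau$. Moreover $\la{h_T,\phi_0}-\la{h_0,\phi_T}\to0$ as $n\to\infty$.
\end{lem}

\begin{proof}
By \eqref{T} and the upper bound on $\kappa$, there is $\e_n\in(0,1)$ such that
\[
|\cT_\tau\zeta|\le(1-\e_n)\big(\kappa_\tau+2b\,m(g_{T-\tau})\big)w\|\zeta\|_Y .
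\]
On the other hand,
\[
y_\tau=e^{-\int_0^\tau\kappa}+\int_0^\tau e^{-\int_{\tau'}^\tau\kappa}\big(\kappa_{\tau'}+2b\,m(g_{T-\tau'})\big)y_{\tau'}d\tau' .
\]
So the right side of \eqref{duh} is a strict contraction for the norm $\sup_\tau\|\zeta_\tau\|_Y/y_\tau$, and it preserves the ball of radius $\|\zeta_0\|_Y$. This gives $\zeta_\tau$.

By Lemma \ref{core}, the function $\phi_\tau-\phi_0-\int_0^\tau L^n_{g_{T-\tau'}}\phi_{\tau'}d\tau'$ is annihilated by $D$. It is $O(\la v^{p+\gamma})$, hence it vanishes.

By \eqref{lip}, $|L_g\phi_\tau|+|L_g^n\phi_\tau|\le C(\la v^{p+\gamma}+m(g))$. We may therefore use $\phi_{T-t}$ as a test function in \eqref{wbe}: multiply it by a smooth compactly supported cutoff, then remove the cutoff by dominated convergence. With \eqref{bil}, we obtain
\[
\la{h_T,\phi_0}-\la{h_0,\phi_T}=\int_0^T\la{h_t,(L_{g_t}-L^n_{g_t})\phi_{T-t}}dt .
\]
This is bounded by $Cy_T\|\zeta_0\|_Y\int_0^Tm(g_t)dt\int_0^{1/n}\theta\beta(\theta)d\theta$, which tends to $0$.
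\end{proof}

\begin{proof}[Proof of Theorem \ref{wp}]
Lemma \ref{dual} gives $\|h_T\|\le y_T\|h_0\|$, and uniqueness follows.

Existence is obtained in the classical way. Let $f_0^n$ be smooth compactly supported densities, obtained from $f_0$ by truncation, normalization and mollification, with $f_0^n\to f_0$ and $m_k(f_0^n)\to m_k(f_0)$ for all $k$. By Arkeryd \cite{Ar}, the equation with kernel $\beta_n$ has a solution $f^n_t$ starting from $f_0^n$, which conserves $\Pi$, has locally bounded moments of all orders, and satisfies the $H$-theorem. Lemma \ref{pov} and the inequality $m_{k+\gamma}\ge m_k^{1+\gamma/k}$ give \eqref{mom} for $f^n$. They also give
\begin{equation}\label{intm}
\int_0^Tm(f_t)dt\le C_{K,T}\quad\text{if }m_p(f_0)\le K,
\end{equation}
with $f^n$ in place of $f$. For Lipschitz $\phi$, the functions $\cA_n\phi$ converge locally uniformly to $\cA\phi$ and are bounded by $C|v-v_*|^{1+\gamma}$, where $1+\gamma<p$. By Ascoli's theorem, a subsequence of $f^n$ converges to a weak solution, which inherits \eqref{mom} and \eqref{intm}. Finally, \eqref{intm} bounds $y_T$, whence \eqref{stab}.
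\end{proof}

\subsection{Moments of the particle system}
In the rest of this section, the initial configuration is deterministic, with empirical measure $\mu$. We set
\[
\delta=\delta(\mu)=\big(m_{2r}(\mu)/N\big)^{1/2}\ge N^{-1/2}.
\]
The process stays in a compact set, by conservation of energy.

\begin{lem}\label{pm}
\emph{(i)} For $k>2$, $\sup_{t\ge0}\E m_k(\mu^N_t)\le C_km_k(\mu)$.

\emph{(ii)} If $m_p(\mu)\le K$ and $T>0$, there is $C=C_{K,T}$ such that
\begin{gather*}
\E\int_0^T\big[m_{2r+\gamma}(\mu^N_t)+t\,m_{2r+2\gamma}(\mu^N_t)\big]dt\le Cm_{2r}(\mu),\\
\E\int_0^Tm(\mu^N_t)dt\le C,\qquad\PP\Big(\int_0^Tm(\mu^N_t)dt>C\Big)\le C\delta .
\end{gather*}

\emph{(iii)} If $m_p(\mu)\le K$, there is $K'\ge K$, depending only on $K$, such that $\sup_{t\ge0}\E(m_p(\mu^N_t)-K')_+\le C_K\delta$.
\end{lem}

\begin{proof}
Applied to the function $m_k$ of the empirical measure, $\cL_N$ gives $\frac N{N-1}$ times the left side of Lemma \ref{pov}. Thus
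\begin{equation}\label{ode}
\frac d{dt}\E m_k(\mu^N_t)\le-a_k\E m_{k+\gamma}(\mu^N_t)+2C_km_2(\mu)^{(k+\gamma)/2}.
\end{equation}
Point (i) follows by Jensen's inequality. For the two expectations in (ii), integrate \eqref{ode} with $k=p$ and with $k=2r$, and then with $k=2r+\gamma$ after multiplying by $t$. From (i) and \eqref{ode} we also get $\E\int_j^{j+1}m_{2r+\gamma}(\mu^N_t)dt\le C_Km_{2r}(\mu)$ for every $j\ge0$.

Let $\cM_t$ be the martingale part of $m_p(\mu^N_t)$. By \eqref{lip}, its predictable bracket has derivative at most $CN^{-1}m_{2p+\gamma}(\mu^N_t)$. Hence $\E\cM_T^2\le C_{K,T}\delta^2$ and $\E(\int_0^te^{-a_p(t-\tau)}d\cM_\tau)^2\le C_K\delta^2$. By Lemma \ref{pov},
\[
a_p\int_0^Tm(\mu^N_t)dt\le K+C_KT+\cM_T,\qquad m_p(\mu^N_t)\le K+C_K+\int_0^te^{-a_p(t-\tau)}d\cM_\tau .
\]
The remaining assertions follow.
\end{proof}

\subsection{Estimate of the fluctuations}

\begin{prop}\label{one}
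If $m_p(\mu)\le K$ and $t\le T$, then
\[
\E\big[1\wedge\|\mu^N_t-S_t\mu\|\big]\le C_{K,T}\,\delta(\mu).
\]
\end{prop}

\begin{proof}
In this proof $f_t=S_t\mu$. All its moments are bounded, by \eqref{mom}.

\step1 We smooth the norm at the scale $\delta$. Let
\[
\rho_t(x)=\frac{\la x^{1-2r}}{1+t\la x^\gamma},\qquad j(t)=\int\rho_t(x)w(x)^2\la x^\gamma dx .
\]
Since $r>p$, we have $\int\rho_tw^2\le C$ and
\[
\int_0^Tj(t)dt=\int\la x^{2p-2r-3}\log(1+T\la x^\gamma)dx<\infty .
\]
Define
\[
\Phi_t(h)=\max_{|\zeta|\le w}\int\Big(\zeta\,\cG h-\frac\delta2\rho_t\zeta^2\Big),\qquad\text{so that}\quad\|h\|-C\delta\le\Phi_t(h)\le\|h\| .
\]
The functional $\Phi_t$ is nonnegative and $1$-Lipschitz. Its maximizer $\zeta(x)$ is the point of $[-w(x),w(x)]$ closest to $\cG h(x)/(\delta\rho_t(x))$. We can therefore write
\begin{equation}\label{dec}
\cG h=\delta\rho_t\zeta+U,\qquad\text{with}\quad U\zeta=|U|w\quad\text{and}\quad\int|U|w\le\Phi_t(h).
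\end{equation}
At each $x$, the maximum is a $C^1$ function of $\cG h(x)$ whose derivative $\zeta(x)$ is $(\delta\rho_t(x))^{-1}$-Lipschitz. With $\phi=\cG\zeta$, this gives for any increment $h'$
\begin{equation}\label{taylor}
\Phi_t(h+h')\le\Phi_t(h)+\la{h',\phi}+\frac1{2\delta}\Big(\|\cG h'\|^2_{(r)}+t\|\cG h'\|_{(r+\gamma/2)}^2\Big).
\end{equation}

\step2 Let $t>0$, let $h$ have finite moments, and let $\zeta,\phi,U$ be as above. We claim that for all $g\in\cP_{p+\gamma}$,
\begin{equation}\label{drift}
\la{h,L_g\phi}\le b\,m(g)\Phi_t(h)+C\delta\big(j(t)+m(g)\big).
\end{equation}
It suffices to prove this for $L^n_g$, with $C$ independent of $n$. By Lemma \ref{core} and \eqref{dec},
\[
\la{h,L^n_g\phi}=\int U(\cT\zeta-\kappa\zeta)+\delta\int\rho_t\zeta\,\cR\phi+\delta\int\rho_t\zeta(J\zeta-\kappa\zeta).
\]
By \eqref{T}, the first term is at most $\int|U|(|\cT\zeta|-\kappa w)\le b\,m(g)\Phi_t(h)$. By \eqref{rem}, the second is at most $C\delta(j(t)+m(g))$. For the third, fix $\theta$ and $v_*$, and note that
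\[
\zeta(v)\big[c^2\zeta(v')+s^2\zeta(v'_*)-\zeta(v)\big]\le\tfrac12\big[\zeta(v')^2-\zeta(v)^2\big]+\theta^2R^{2p-4}.
\]
Step 1 of the proof of Lemma \ref{core} shows that, for any $F\ge0$,
\begin{equation}\label{canc}
\int|z|^\gamma\oint F(v')\,dv=c^{-3-\gamma}\int|z|^\gamma F(v)\,dv .
\end{equation}
Taking $F=\rho_t\zeta^2$, we obtain
\begin{multline*}
\int\rho_t(v)|z|^\gamma\oint\big[\zeta(v')^2-\zeta(v)^2\big]dv\\
=(c^{-3-\gamma}-1)\int|z|^\gamma\rho_t\zeta^2dv+\int|z|^\gamma\oint\zeta(v')^2\big[\rho_t(v)-\rho_t(v')\big]dv .
\end{multline*}
As a function of $y=\la x$, the weight $\rho_t$ is decreasing, with derivative at least $-C\rho_t/y$. Thus $\rho_t(v)-\rho_t(v')\le C\theta R\rho_t(v)/\la v$. All the contributions are therefore bounded above by
\[
C\theta\int\rho_t(v)\la v^{-1}R^{2p-3+\gamma}dv\le C\theta\big(j(t)+\la{v_*}^{p+\gamma}\big),
\]
where we used $2p-3\le p$. Integrating against $\beta_n(\theta)d\theta\,g(dv_*)$ proves \eqref{drift}.

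\step3 For a configuration $\bv$ with empirical measure $\mu_\bv$, let $F(t,\bv)=\Phi_t(\mu_\bv-f_t)$. This function is locally Lipschitz in $\bv$. The potential $\cG(\mu_\bv-f_t)$ is continuous in $(t,\bv)$ with values in $L^1(w\,dx)$, so the maximizer $\zeta$ is continuous for local convergence in measure. By the envelope theorem and \eqref{wbe}, $F$ has for $t>0$ the continuous time derivative
\[
\partial_tF=-\frac12\la{f_t\otimes f_t,\cA\phi}-\frac\delta2\int\partial_t\rho_t\,\zeta^2\le-\frac12\la{f_t\otimes f_t,\cA\phi}+\delta j(t).
\]
A collision changes $\mu_\bv$ by $h'=N^{-1}(\delta_{v'}+\delta_{v'_*}-\delta_v-\delta_{v_*})$. By Lemma \ref{ell}-(ii), $\|\cG h'\|_{(k)}^2\le CN^{-2}\theta R^{2k}$ for $k\in[2,4]$. Since $\int\theta\beta(\theta)d\theta<\infty$, \eqref{taylor} gives
\[
\cL_NF\le\frac N{2(N-1)}\la{\mu_\bv\otimes\mu_\bv,\cA\phi}+\frac C{\delta N}\big[m_{2r+\gamma}(\mu_\bv)+t\,m_{2r+2\gamma}(\mu_\bv)\big].
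\]
Let $g=\frac12(\mu_\bv+f_t)$. Replacing $N/(N-1)$ by $1$ costs at most $Cm(g)/N\le C\delta m(g)$. Hence, by \eqref{bil} and \eqref{drift},
\[
(\partial_t+\cL_N)F\le b\,m(g)F+C\delta\big(j(t)+m(g)\big)+\frac C{\delta N}\big[m_{2r+\gamma}(\mu_\bv)+t\,m_{2r+2\gamma}(\mu_\bv)\big].
\]

\step4 Let $g_t=\frac12(\mu^N_t+f_t)$ and $Z_t=\exp(-b\int_0^tm(g_\tau)d\tau)\le1$. Apply It\^o's formula to $Z_t\Phi_t(\mu^N_t-f_t)$ on $[t',t]$ and let $t'\downarrow0$. This process vanishes at time $0$, so Lemma \ref{pm}-(ii) and \eqref{intm} give
\[
\E\big[Z_t\Phi_t(\mu^N_t-f_t)\big]\le C_{K,T}\Big(\delta+\frac{m_{2r}(\mu)}{\delta N}\Big)=2C_{K,T}\,\delta .
\]
By the same two results, $Z_T$ is bounded below by a positive constant outside an event of probability at most $C_{K,T}\delta$. Since $\|h\|\le\Phi_t(h)+C\delta$, the proof is complete.
\end{proof}

\section{The second comparison: large times}\label{large}

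We now fix $f_0\in\cP_p$, not a Dirac mass, and write $f_t=S_tf_0$. Constants may depend on $f_0$. Let $M$ be the Maxwellian with $\Pi M=\Pi f_0$; it is a stationary solution. By \eqref{mom}, for $K_6$ large enough the convex set
\[
\cK=\{\mu:\ m_2(\mu)\le m_2(f_0)+1,\ m_6(\mu)\le K_6\}
\]
is invariant under $S_t$, and contains $S_1\mu$ for all $\mu\in\cP_p$ with $m_2(\mu)\le m_2(f_0)+1$. It is weakly compact. By Lemma \ref{ell}-(i), $\|\cdot\|$ metrizes weak convergence on $\cK$.

For $K\ge1$, let $\cC_K$ be the set of probability measures $g$ such that $m(g)\le K$ and $g\ge\tilde g(v)dv$ for some function with $0\le\tilde g\le K\ind_{\BB_K}$ and $\int\tilde g\ge1/K$.

\subsection{Return to equilibrium}

\begin{lem}\label{return}
Let $\mu\in\cK$ with $\Pi\mu=\Pi M$, and let $\mu_t=S_t\mu$. Then $M$ is a limit point of $\mu_t$ as $t\to\infty$. Moreover, there is $K$ such that $\mu_t\in\cC_K$ for all large $t$.
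\end{lem}

\begin{proof}
\step1 Suppose first that $\mu$ has a density with finite entropy $H(\mu)=\int\mu\log\mu$. The initial entropies of the approximations used for Theorem \ref{wp} are then bounded. Consider
\[
\mathcal E(f)=\iiint(1\wedge|v-v_*|)\Big(\sqrt{f(v')f(v'_*)}-\sqrt{f(v)f(v_*)}\Big)^2d\sigma\,dv\,dv_* .
\]
The integrand is even in $\sigma$, and $B\ge C^{-1}|v-v_*|^\gamma$ for $\theta\le\pi/2$. So the entropy dissipation for $\beta_n$ controls the part of $\mathcal E$ where $1/n\le\theta\le\pi-1/n$. The functional $\mathcal E$ and these parts are convex in $f\otimes f$, hence lower semicontinuous for weak $L^1$ convergence. The same is true of $H$ on densities of bounded energy. Passing to the limit in the $H$-theorem, we get
\[
\sup_{t\ge0}H(\mu_t)<\infty,\qquad\int_0^\infty\mathcal E(\mu_t)dt<\infty .
\]
The family $(\mu_t)$ is thus uniformly integrable and tight, so it is contained in some $\cC_K$. Along some sequence $t_j\to\infty$, it converges weakly in $L^1$ to a density $f$ with $\mathcal E(f)=0$. Such a density is Maxwellian (see \cite{Vrev}), and so $f=M$.

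\step2 Assume \eqref{HP}. Fournier \cite[Theorem 1.3]{Fo} proves the following under this assumption. If a conservative weak solution does not start from a Dirac mass, and all its moments are bounded on $[t_0,\infty)$ for each $t_0>0$, then it has a density with finite entropy at every positive time. So Step 1 applies to $\mu_1$.

\step3 Assume \eqref{HS}. Define $Q^+$ by $\la{Q^+(f,g),\phi}=\iiint B\,\phi(v')d\sigma f(dv)g(dv_*)$. We have $\int|v-v_*|^2\mu_t(dv_*)\ge C^{-1}\la v^2$ and $\int|v-v_*|^4\mu_t(dv_*)\le C\la v^4$. By H\"older's inequality, the collision frequency is therefore bounded below by some $\kappa_0>0$. Using Duhamel's formula twice, we obtain
\[
\mu_t\le\lambda_t+\int_0^t\int_0^\tau e^{-\kappa_0(t-\tau')}Q^+\big(Q^+(\mu_{\tau'},\mu_{\tau'}),\mu_\tau\big)d\tau'd\tau ,
\]
where $\lambda_t$ is a measure of mass at most $C(1+t)e^{-\kappa_0t}$.

We examine $Q^+(Q^+(\delta_{v_1},\delta_{v_2}),\delta_{v_3})$. The first collision produces the velocity $y=\frac12(v_1+v_2)+\frac12|v_1-v_2|\sigma$. The second produces a velocity $x$ on the sphere with diameter $[y,v_3]$. Given $\e\in(0,1)$, discard the configurations in which one of the two angles, or $|v_1-v_2|$, or $|y-v_3|$, is smaller than $\e$. Since $\beta$ is bounded, the discarded mass is at most $C\e^\gamma(\la{v_1}+\la{v_2}+\la{v_3})^2$.

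On the remaining part, the product of the two kernels is at most $C\e^{-2}|v_1-v_2|^\gamma|y-v_3|^\gamma$, and $|x-v_3|\ge\e/\sqrt2$. The image of the surface measure of the second collision is $4|y-v_3|^{-1}\delta_0\big((x-y)\cdot(x-v_3)\big)dx$. Since $\sigma\cdot e$ is uniformly distributed on $[-1,1]$ for any unit vector $e$,
\[
\int_{\Sp}\delta_0\big((x-y)\cdot(x-v_3)\big)d\sigma\le\frac{4\pi}{|v_1-v_2|\,|x-v_3|}.
\]
As $\gamma\le1$, the remaining part has a density bounded by $C\e^{-5}$.

Consequently $\mu_t$ is dominated by the sum of a density bounded by $C\e^{-5}$ and a measure of mass at most $C\e^\gamma+C(1+t)e^{-\kappa_0t}$. Taking $\e$ small shows that $\mu_t\in\cC_K$ for large $t$. Moreover, any limit point $\mu_\infty$ satisfies $\mu_\infty(O)\le C\e^{-5}|O|+C\e^\gamma$ for all open sets $O$ and all $\e$. Hence $\mu_\infty(O)\le C|O|^{\gamma/(5+\gamma)}$. So $\mu_\infty$ has a density in weak $L^{1+\gamma/5}$, and its entropy is finite. The set of limit points of $\mu_t$ is closed, and it is invariant under the flow by \eqref{stab}. By Step 1 applied to $\mu_\infty$, it contains $M$.
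\end{proof}

Since $M\in\cK$ and $f_1\in\cK$, we can fix $t_0\ge1$ and $K_*$ such that
\begin{equation}\label{ref}
\tfrac12(\mu+\tilde\mu)\in\cC_{K_*}\quad\text{for all }\mu\in\cK\text{ and }\tilde\mu\in\mathcal F:=\{M\}\cup\{f_t:t\ge t_0\}.
\end{equation}

\subsection{Damping of oscillations}
Inequality \eqref{T} gives no decay at bounded velocities. We now obtain decay for test functions which are small in a weak sense.

\begin{lem}\label{damp}
There are $A,\lambda,\eta_0>0$ with the following property. Let $W=w+A$, $n\ge2$ and $g\in\cC_{K_*}$. If $|\zeta|\le W$ and $\|\cG\zeta\|_{L^2(M)}\le\eta_0$, then
\[
|\cT\zeta|\le(\kappa-\lambda\la v^\gamma)W .
\]
\end{lem}

\begin{proof}
\step1 Choose $R_0$ such that $a\la v^\gamma w\ge bK_*$ outside $\BB_{R_0}$. With $\tilde g$ as in the definition of $\cC_{K_*}$, let
\[
J_0\zeta(v)=\int_{\rd}\int_{\pi/4}^{\pi/2}|z|^\gamma c^2\oint\zeta(v')\,\beta(\theta)d\theta\,\tilde g(v_*)dv_* .
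\]
The operator $J-J_0$ is positive. The bounds on $\tilde g$ imply $J_01\ge\lambda_0$ for some $\lambda_0>0$ depending only on $K_*$ and $B$. Set $A=(bK_*+1)/\lambda_0$. We show in Step 2 that, if $\eta_0$ is small enough,
\begin{equation}\label{claim}
\cN(\cG\zeta)\le3C_0\qquad\text{and}\qquad|J_0\zeta|\le1\ \text{ on }\BB_{R_0}.
\end{equation}
Assume this for now. Since $J1=\kappa$, \eqref{lyap} and \eqref{rem} give
\[
JW+|\cR\cG\zeta|\le\kappa W-2a\la v^\gamma w+bK_* .
\]
Outside $\BB_{R_0}$ we use $|J\zeta|\le JW$. On $\BB_{R_0}$ we use $|J\zeta|\le(J-J_0)W+1\le JW-bK_*$. In both cases $|\cT\zeta|\le\kappa W-a\la v^\gamma w$. The lemma follows with $\lambda=a/(1+A)$.

\step2 To prove \eqref{claim}, it suffices to check it for large $j$ along any sequences $\zeta_j$, $\tilde g_j$ and $v_j\in\BB_{R_0}$ such that $|\zeta_j|\le W$ and $\cG\zeta_j\to0$ in $L^2(M)$. Then $\zeta_j=D\cG\zeta_j$ tends to $0$ in distributions, hence weakly-$*$ in $L^\infty$ of every ball.

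Let $O$ be a ball outside which $w\ge A$. We have $\cN(\cG(\zeta_j\ind_{O^c}))\le2C_0$. The functions $\cG(\zeta_j\ind_O)$ tend to $0$ pointwise, and are bounded for $\cN_{2,\alpha'}$ for every $\alpha'<1$. Since $p>2$, Ascoli's theorem shows that they tend to $0$ for $\cN$. This proves the first inequality.

The vector $v'-v$ has length $s|z|$ and makes the angle $(\pi-\theta)/2$ with $v_*-v$. Hence, with $\xi_j=\zeta_j(v_j+\cdot)$,
\[
|J_0\zeta_j(v_j)|\le C\int_{\BB_{K_*+R_0}}|\bar\xi_j(y)|dy,\qquad\bar\xi_j(y)=\int_{\pi/4}^{\pi/2}c^2\,\Sigma_{(\pi-\theta)/2}\xi_j(sy)\,\beta(\theta)d\theta .
\]
Fix $\ell>0$ and expand $\bar\xi_j(\ell\,\cdot)$ in spherical harmonics. Its coefficient on a harmonic $Y_l$ of degree $l$ is
\[
\int_{\pi/4}^{\pi/2}c^2P_l(s)\int_{\Sp}\xi_j(s\ell\omega)Y_l(\omega)d\omega\,\beta(\theta)d\theta .
\]
This is the integral of $\xi_j$ against a fixed bounded function with compact support. It tends to $0$, because $\xi_j\to0$ weakly-$*$. The part of degree larger than $l_0$ has $L^2(\Sp)$ norm at most $C\sup_{l>l_0}\sup_\theta|P_l(s)|$. This tends to $0$ as $l_0\to\infty$, because $s$ stays in a compact subset of $(-1,1)$. So $\bar\xi_j(\ell\,\cdot)\to0$ in $L^2(\Sp)$ for each $\ell$, and $J_0\zeta_j(v_j)\to0$ by dominated convergence.
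\end{proof}

\subsection{Contraction of the flow}
Let $P$ be the orthogonal projection of $L^2(M)$ onto the span of $1,v,|v|^2$. The operator $L^n_M$ is symmetric in $L^2(M)$ and vanishes on this span. There is $\lambda_1>0$ such that for all $n\ge2$,
\begin{equation}\label{gap}
(L^n_M\phi,\phi)_{L^2(M)}\le-\lambda_1\|\phi-P\phi\|^2_{L^2(M)}.
\end{equation}
Indeed, Baranger and Mouhot \cite[Theorem 1.1]{BM} prove such a gap for kernels $|v-v_*|^\gamma b_0(\cos\theta)$ with
\[
\inf_{\sigma_1,\sigma_2}\int_{\Sp}\min\{b_0(\sigma_1\cdot\sigma),b_0(\sigma_2\cdot\sigma)\}d\sigma>0 .
\]
The indicator function of $\pi/4\le\theta\le3\pi/4$ satisfies this condition, since this band covers more than half of the sphere. After symmetrization in $\sigma$, all our truncated kernels dominate a fixed multiple of the corresponding kernel.

\begin{lem}\label{local}
There are $T_*,\eta_*,C>0$ with the following property. Let $\mu\in\cK$ and $\tilde\mu\in\mathcal F$. If $\|S_t\mu-M\|\le\eta_*$ and $\|S_t\tilde\mu-M\|\le\eta_*$ for all $t\le T_*$, then
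\[
\|S_{T_*}\mu-S_{T_*}\tilde\mu\|\le\tfrac12\|\mu-\tilde\mu\|+C|\Pi\mu-\Pi\tilde\mu| .
\]
\end{lem}

\begin{proof}
Let $h_t$ and $g_t$ be the difference and the half-sum of the two solutions, and write $T=T_*$, to be chosen. By \eqref{ref}, $g_t\in\cK\cap\cC_{K_*}$. Take $\phi=\cG\zeta$ with $|\zeta|\le w$, and set $\phi_0=\phi-P\phi$ and $\zeta_0=D\phi_0$. Then
\[
|\la{h_T,P\phi}|\le C|\Pi\mu-\Pi\tilde\mu|,\qquad\|\zeta_0\|_Y+\|\phi_0\|_{L^2(M)}\le C_2 ,
\]
for some constant $C_2$. Let $\zeta_\tau,\phi_\tau$ be given by Lemma \ref{dual}. It is enough to prove that $\|\zeta_T\|_Y\le1/2$ for all $n$.

\step1 We show that $\phi_\tau$ decays in $L^2(M)$. Let
\[
\omega(\eta)=\sup\big\{\|(L^n_g-L^n_M)\cG\xi\|_{L^2(M)}:\ n\ge2,\ |\xi|\le w,\ g\in\cK,\ \|g-M\|\le\eta\big\}.
\]
For fixed $v$, the functions $\cA_n\cG\xi(v,\cdot)$ are locally equicontinuous and bounded by $CR^{p+\gamma}$, by Lemma \ref{ell}-(i) and \eqref{lip}. Since $p+\gamma<6$, dominated convergence gives $\omega(\eta)\to0$ as $\eta\to0$.

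By Lemma \ref{dual}, $\|\zeta_\tau\|_Y\le C_T$. Thus $\partial_\tau\phi_\tau=L^n_M\phi_\tau+e_\tau$ with $\|e_\tau\|_{L^2(M)}\le C_T\omega(\eta_*)$. By \eqref{gap} and $P\phi_0=0$,
\[
\|\phi_\tau\|_{L^2(M)}\le C_2e^{-\lambda_1\tau}+2TC_T\,\omega(\eta_*).
\]
Set $\lambda'=\min(\lambda/2,\lambda_1)$, $C_3=C_2\max(1,2/\eta_0)$ and $\bar y_\tau=C_3e^{-\lambda'\tau}$. Choose $T$ so that $(1+A)\bar y_T\le1/2$. Then choose $\eta_*$ so small that $\|\phi_\tau\|_{L^2(M)}\le\eta_0\bar y_\tau$ on $[0,T]$.

\step2 Let $\Theta=\sup_{\tau\le T}\sup_v|\zeta_\tau(v)|/(\bar y_\tau W(v))$, which is finite. Suppose that $\Theta>1$. Lemma \ref{damp} applies to $\zeta_\tau/(\Theta\bar y_\tau)$. Since $\kappa_\tau\le C_n\la v^\gamma$, there is $\e_n\in(0,1)$ such that
\[
|\cT_\tau\zeta_\tau|\le\Theta\bar y_\tau(\kappa_\tau-\lambda\la v^\gamma)W\le(1-\e_n)\Theta\,(\kappa_\tau-\lambda')\bar y_\tau W .
\]
Insert this in \eqref{duh}, and use $|\zeta_0|\le\bar y_0W$ together with
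\[
\bar y_\tau=e^{-\int_0^\tau\kappa}\bar y_0+\int_0^\tau e^{-\int_{\tau'}^\tau\kappa}(\kappa_{\tau'}-\lambda')\bar y_{\tau'}d\tau' .
\]
We get $\Theta\le\max\{1,(1-\e_n)\Theta\}$, a contradiction. Hence $\Theta\le1$, and $\|\zeta_T\|_Y\le(1+A)\bar y_T\le1/2$.
\end{proof}

\begin{prop}\label{contr}
There are $\eta,t_1>0$ with the following property. For each $K$ there are $T,C$ such that, whenever $t\ge t_1$, $m_p(\mu)\le K$ and $|\Pi\mu-\Pi f_0|\le\eta$,
\[
\|S_T\mu-f_{t+T}\|\le\tfrac12\|\mu-f_t\|+C|\Pi\mu-\Pi f_0| .
\]
\end{prop}

\begin{proof}
\step1 By \eqref{stab}, there is $\eta_1>0$ such that $\mu\in\cK$ and $\|\mu-M\|\le\eta_1$ imply $\|S_t\mu-M\|\le\eta_*$ for $t\le T_*$. If moreover $|\Pi\mu-\Pi M|\le\eta_2$ with $\eta_2$ small enough, Lemma \ref{local} with $\tilde\mu=M$ gives $\|S_{T_*}\mu-M\|\le\eta_1$. By induction, such a $\mu$ satisfies $\|S_t\mu-M\|\le\eta_*$ for all $t\ge0$.

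\step2 For integers $j\ge1$, the sets
\[
\big\{\mu\in\cK:\ |\Pi\mu-\Pi M|\le1/j,\ \ \|S_t\mu-M\|\ge\eta_1\text{ for all }t\le j\big\}
\]
are compact and decreasing. Their intersection is empty by Lemma \ref{return}, so one of them, of index $j$, is empty. Let $\eta=\min(1/j,\eta_2)$. By Step 1, every $\mu\in\cK$ with $|\Pi\mu-\Pi M|\le\eta$ satisfies $\|S_t\mu-M\|\le\eta_*$ for all $t\ge j$.

\step3 Let $t_1=\max(t_0,j+1)$, and let $t,\mu$ be as in the statement. Then $S_1\mu\in\cK$. By \eqref{mom} and \eqref{stab}, $\|S_{j+1}\mu-f_{t+j+1}\|\le C_K\|\mu-f_t\|$. From that time on, both solutions stay within $\eta_*$ of $M$. Apply Lemma \ref{local} $k$ times, where $2^{-k}C_K\le1/2$, and take $T=j+1+kT_*$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{gen}]
By conditioning, we may assume that the initial configuration is deterministic, with empirical measure $\mu$. Write $h_t=\mu^N_t-f_t$, $d=\|h_0\|$ and $\delta=\delta(\mu)$. We must show that $\E\|h_t\|\le C(d+\delta)$.

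By \eqref{easy}, there is $d_0>0$ such that $d\le d_0$ implies $m_p(\mu)\le K:=m_p(f_0)+1$ and $|\Pi\mu-\Pi f_0|\le\eta$. If $d>d_0$, then \eqref{easy}, \eqref{mom} and Lemma \ref{pm}-(i) give $\E\|h_t\|\le C(1+d)\le Cd$.

Assume now that $d\le d_0$. Let $K'$ be given by Lemma \ref{pm}-(iii), and set
\[
L=K'+1+\sup_{t\ge0}m_p(f_t),\qquad e(t)=\E\big[L\wedge\|h_t\|\big].
\]
By that lemma and \eqref{easy}, $\E\|h_t\|\le e(t)+C\delta$. Also, the event $\Gamma_t=\{m_p(\mu^N_t)\le K'+1\}$ has probability at least $1-C\delta$, and $\|h_t\|\le L$ on $\Gamma_t$.

Let $T$ be given by Proposition \ref{contr} for the bound $K'+1$. Since $\Pi\mu^N_t=\Pi\mu$, we have on $\Gamma_t$, for $t\ge t_1$,
\[
\|h_{t+T}\|\le\|\mu^N_{t+T}-S_T\mu^N_t\|+\tfrac12\|h_t\|+Cd .
\]
Condition on the past at time $t$ and apply Proposition \ref{one}. This gives
\[
e(t+T)\le\tfrac12e(t)+Cd+C\,\E\delta(\mu^N_t)+L\,\PP(\Gamma_t^c)\le\tfrac12e(t)+C(d+\delta),
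\]
where we used Lemma \ref{pm}-(i) with $k=2r$. For $t\le t_1+T$, Proposition \ref{one} and \eqref{stab} give directly $e(t)\le C(d+\delta)$. Hence $\sup_{t\ge0}e(t)\le C(d+\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mr}]
If $f_0$ is a Dirac mass, then $\mu^N_t=f_t$ for all $t$. Otherwise, take $2<p<r\le\min(3,q)$. By Cauchy--Schwarz and $r>p$, we have $\|h\|\le C\|\cG h\|_{(r)}$. Let $\epsilon_1,\dots,\epsilon_N$ be independent random signs. Symmetrization in the Hilbert norm $\|\cdot\|_{(r)}$ and Lemma \ref{ell}-(ii) give
\[
\E\|\mu^N_0-f_0\|\le\frac CN\,\E\Big\|\sum_i\epsilon_iG(V^i_0,\cdot)\Big\|_{(r)}\le\frac CN\,\E\Big(\sum_i\la{V^i_0}^{2r}\Big)^{1/2}=C\,\E\delta(\mu^N_0).
\]
By Lemma \ref{w2} and Theorem \ref{gen}, it only remains to bound $\E\delta(\mu_0^N)$.

If $q>4$, choose $r\le q/2$. Then $\E\delta(\mu^N_0)\le(m_{2r}(f_0)/N)^{1/2}$, which proves (i).

If $q\le4$, then $q<2r$, and so
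\[
\E\delta(\mu^N_0)\le\frac1N\,\E\Big(\sum_i\la{V_0^i}^q\Big)^{r/q}\le m_q(f_0)^{r/q}N^{-1+r/q}.
\]
Choosing $r\le2+q\e$ proves (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} F. Abrahamsson, Strong $L^1$ convergence to equilibrium without entropy conditions for the Boltzmann equation, \emph{Comm. Partial Differential Equations} 24 (1999).

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani and B. Wennberg, Entropy dissipation and long-range interactions, \emph{Arch. Ration. Mech. Anal.} 152 (2000).

\bibitem{Ar} L. Arkeryd, On the Boltzmann equation, I and II, \emph{Arch. Rational Mech. Anal.} 45 (1972).

\bibitem{BM} C. Baranger and C. Mouhot, Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials, \emph{Rev. Mat. Iberoamericana} 21 (2005).

\bibitem{Bo} A. V. Bobylev, The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules, \emph{Soviet Sci. Rev. Sect. C} 7 (1988).

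\bibitem{BB} K. Bo\l botowski and G. Bouchitt\'e, Sharp inequalities between Zolotarev and Wasserstein distances in $\mathrm P_2(\mathbb R^d)$, arXiv:2511.00232.

\bibitem{CF} R. Cortez and J. Fontbona, Quantitative uniform propagation of chaos for Maxwell molecules, \emph{Comm. Math. Phys.} 357 (2018).

\bibitem{Fo} N. Fournier, Finiteness of entropy for the homogeneous Boltzmann equation with measure initial condition, \emph{Ann. Appl. Probab.} 25 (2015), 860--897.

\bibitem{FG} N. Fournier and A. Guillin, On the rate of convergence in Wasserstein distance of the empirical measure, \emph{Probab. Theory Related Fields} 162 (2015).

\bibitem{FH} N. Fournier and D. Heydecker, Stability, well-posedness and regularity of the homogeneous Landau equation for hard potentials, \emph{Ann. Inst. H. Poincar\'e C} 38 (2021).

\bibitem{FM16} N. Fournier and S. Mischler, Rate of convergence of the Nanbu particle system for hard potentials and Maxwell molecules, \emph{Ann. Probab.} 44 (2016), 589--627.

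\bibitem{FM26} N. Fournier and S. Mischler, Propagation of chaos for the homogeneous Boltzmann equation with moderately soft potentials, arXiv:2512.24065.

\bibitem{HM} M. Hairer and J. C. Mattingly, Yet another look at Harris' ergodic theorem for Markov chains, in \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}, Birkh\"auser, 2011.

\bibitem{H19} D. Heydecker, Pathwise convergence of the hard spheres Kac process, \emph{Ann. Appl. Probab.} 29 (2019).

\bibitem{H22} D. Heydecker, Kac's process with hard potentials and a moderate angular singularity, \emph{Arch. Ration. Mech. Anal.} 244 (2022).

\bibitem{Kac} M. Kac, Foundations of kinetic theory, in \emph{Proc. Third Berkeley Symp. Math. Statist. Probab.}, vol. III, 1956.

\bibitem{Li} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications, I and II, \emph{J. Math. Kyoto Univ.} 34 (1994).

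\bibitem{LXZ} C. Liu, L. Xu and A. Zhang, Rate of convergence of the Kac particle system for the Boltzmann equation with hard potentials, arXiv:2409.04031.

\bibitem{LXZ26} C. Liu, L. Xu and A. Zhang, Quantitative propagation of chaos for the Boltzmann equation with moderately soft potentials, arXiv:2607.13825.

\bibitem{LM} X. Lu and C. Mouhot, On measure solutions of the Boltzmann equation, part II: rate of convergence to the equilibrium, \emph{J. Differential Equations} 258 (2015).

\bibitem{MM} S. Mischler and C. Mouhot, Kac's program in kinetic theory, \emph{Invent. Math.} 193 (2013).

\bibitem{No} J. Norris, A consistency estimate for Kac's model of elastic collisions in a dilute gas, \emph{Ann. Appl. Probab.} 26 (2016).

\bibitem{Rio} E. Rio, Upper bounds for minimal distances in the central limit theorem, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45 (2009).

\bibitem{Sz} A.-S. Sznitman, \'Equations de type de Boltzmann, spatialement homog\`enes, \emph{Z. Wahrsch. Verw. Gebiete} 66 (1984).

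\bibitem{Vrev} C. Villani, A review of mathematical topics in collisional kinetic theory, in \emph{Handbook of Mathematical Fluid Dynamics}, vol. I, North-Holland, 2002.

\bibitem{Vot} C. Villani, \emph{Topics in Optimal Transportation}, American Mathematical Society, 2003.

\end{thebibliography}

\end{document}
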